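\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{sublemma}{Lemma}[theorem]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\uB}{\Gamma^\infty}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\Pc}{P_{\omega_1}}
\title{Sealing without supercompactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Woodin's Sealing principle asserts that forcing cannot change the theory of
$L(\uB,\R)$, the model generated by the universally Baire sets, and that this
is a model of determinacy with no other sets of reals. Assume that there is a
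proper class of Woodin cardinals. We prove that a proper class of strongly
compact cardinals implies Sealing, with no preparatory collapse. A single
strongly compact cardinal $\delta$ already makes $L(\uB,\R)$ the derived model
of an elementary submodel of the universe, and freezes its theory under forcing
of size less than $\delta$. We also prove that Martin's Maximum seals
$L(\uB,\R)$ under forcing with the nonstationary ideal on $\omega_1$. It
follows that Martin's Maximum cannot be forced over a model of
$V=\text{Ultimate }L$ without collapsing $\omega_1$.
\end{abstract}

Large cardinals make the theory of $L(\R)$ immune to forcing. If there is a
proper class of Woodin cardinals, the same is true of $L(A,\R)$ for each
universally Baire set $A$. It is much harder to treat all these sets at once,
because forcing creates new universally Baire sets, which may be more
complicated than any in the ground model. Sealing is the assertion that the
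model $L(\uB,\R)$ generated by all of them is nevertheless immune to forcing.
Sargsyan and Trang \cite{ST} have explained why it matters which large
cardinals imply Sealing: such cardinals can have no canonical inner model of
the familiar kind.

Woodin proved that if there is a proper class of Woodin cardinals and $\delta$
is supercompact, then Sealing holds once $2^{2^\delta}$ has been collapsed to
$\omega$ (see \cite[\S3.4]{Larson}). Recently Poveda \cite{Poveda} derived the
related principle of Tower Sealing from the same hypothesis with no collapse,
and concluded that Woodin's axiom $V=\text{Ultimate }L$ is incompatible with a
supercompact cardinal. This leaves two problems. Does strong compactness
suffice for sealing? And can a forcing axiom take the place of the supercompact
cardinal?

We answer the first by proving Sealing from a proper class of strongly compact
cardinals and a proper class of Woodin cardinals (Theorem \ref{sealing}). Each
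strongly compact cardinal takes care of the forcing below it (Theorem
\ref{derived}); whether one of them can take care of all forcing is left open.
For the second we obtain one instance of sealing, though not the full
principle. Under Martin's Maximum, the generic ultrapower by the nonstationary
ideal has exactly the universally Baire sets of the generic extension (Theorem
\ref{mm}). This is enough to show that Martin's Maximum fails in every
$\omega_1$-preserving forcing extension of a model of $V=\text{Ultimate }L$
(Corollary \ref{ultimate}), whatever large cardinals that model may have.

The proofs use a forcing due to Poveda, which adds an elementary submodel of
the universe by countable end extensions. Its projection and covering
properties, and the idea of recovering the universe as a generic ultrapower of
the submodel, are Lemmas 2.6, 2.12 and 2.17 of \cite{Poveda}, where they are
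proved for a supercompact cardinal. Poveda notes a related argument of De Bondt
and Veli\v{c}kovi\'c. We prove these properties under our two hypotheses. In
the strongly compact case we then show that the reals of $V$ are those of a
L\'evy collapse of the submodel, which provides the homogeneity needed for
generic absoluteness.

Throughout, forcing means set forcing, $\R=\omega^\omega$, and $P_\delta(I)$ is
the set of subsets of $I$ of size less than $\delta$. We write $f[w]$ for the
image of $w$ under $f$.

\section{The Sealing principle}

Two trees $T,T^*$ are \emph{${<}\kappa$-complementing} if their projections
$p[T]$ and $p[T^*]$ are complements in every extension by a poset of size less
than $\kappa$. In this case $A=p[T]$ is \emph{${<}\kappa$-universally Baire}.
Its \emph{canonical extension} to such a model $V[g]$ is $A_g=p[T]^{V[g]}$,
which does not depend on the choice of trees. A set is \emph{universally Baire}
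\cite{FMW} if it is ${<}\kappa$-universally Baire for all $\kappa$, and $\uB$
is the collection of these sets. We write $\uB_g$ and $\R_g$ for the
universally Baire sets and the reals of $V[g]$. \emph{Sealing} is the assertion
that, for all successive generic extensions $V\subseteq V[g]\subseteq V[g*h]$,
\begin{enumerate}
\item $L(\uB_g,\R_g)\models\AD^+$, and its sets of reals are exactly the
members of $\uB_g$;
\item there is an elementary embedding
$L(\uB_g,\R_g)\to L(\uB_{g*h},\R_{g*h})$ sending each $A\in\uB_g$ to $A_h$.
\end{enumerate}

We need some standard facts. A \emph{tower} is a sequence of countably complete
ultrafilters $\mu_n$ on $Z^n$, each projecting to the previous one. It is
\emph{countably complete} if for every choice of $B_n\in\mu_n$ there is
$u\in Z^\omega$ with $u\res n\in B_n$ for all $n$. This fails exactly when
there is a \emph{descending sequence}, that is, a sequence of ordinal-valued
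functions $f_n$ with $f_{n+1}(u)<f_n(u\res n)$ for $\mu_{n+1}$-almost all $u$.
A \emph{$\kappa$-complete system} is a family
$\vec\mu=\langle\mu_{s,t}:s,t\in\omega^{<\omega},\ |s|=|t|\rangle$ of
$\kappa$-complete ultrafilters on the sets $Z^{|s|}$, for some ordinal $Z$,
such that $\langle\mu_{x\res n,y\res n}:n<\omega\rangle$ is a tower for all
reals $x,y$. Let $W(\vec\mu)$ be the set of $x$ for which this tower is
countably complete for some $y$. Proofs of the next three facts can be found in
\cite{Larson} and \cite{Steel}.

\begin{fact}\label{measures}
Let $\kappa$ be inaccessible, and let $g$ be generic for a poset of size less
than $\kappa$.
\begin{enumerate}
\item[(a)] {\rm(L\'evy, Solovay)} The $\kappa$-complete ultrafilters of $V[g]$
on a ground model set are exactly those generated by $\kappa$-complete
ultrafilters of $V$. Modulo such an ultrafilter, every ordinal-valued function
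in $V[g]$ equals one in $V$.
\item[(b)] {\rm(Martin, Solovay)} If $\vec\mu$ is a $\kappa$-complete system,
then $W(\vec\mu)$ is ${<}\kappa$-universally Baire, and
$W(\vec\mu)_g=W(\vec\mu)^{V[g]}$.
\item[(c)] {\rm(Woodin)} If there is a Woodin cardinal above $\kappa$, then
every universally Baire set is $W(\vec\mu)$ for some $\kappa$-complete system
$\vec\mu$.
\end{enumerate}
\end{fact}

\begin{fact}[Martin, Steel, Woodin]\label{woodins}
Suppose that there is a proper class of Woodin cardinals.
\begin{enumerate}
\item[(a)] If $A\in\uB$, then $(A,\R)^\#\in\uB$ and $L(A,\R)\models\AD^+$.
\item[(b)] Statements about a real $x$ of the form ``there is $B\in\uB$ such
that $(H(\omega_1),\in,B)\models\varphi(x)$'' are absolute between $V$ and its
generic extensions.
\end{enumerate}
\end{fact}

\begin{fact}[Woodin]\label{symmetric}
Let $\delta$ be inaccessible in a transitive model $N$ of {\rm ZFC}, and let
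$R$ be a set of reals in a generic extension of $N$. Suppose that each $x\in R$
lies in an extension of $N$ by a poset of size less than $\delta$, that each
ordinal below $\delta$ is countable in $N[x]$ for some $x\in R$, and that
$\R\cap N[x,y]\subseteq R$ for $x,y\in R$. Then in a further generic extension
there is an $N$-generic $g\subseteq\Col(\omega,{<}\delta)$ with
$\R\cap N[g]=R$.
\end{fact}

Suppose that $\delta$ is inaccessible and $g\subseteq\Col(\omega,{<}\delta)$ is
$V$-generic. Put $\R^*=\R_g$. If $x\in\R^*$ and $B$ is universally Baire in
$V[x]$, let $B^*$ be the union of the canonical extensions of $B$ to the models
$V[x,y]$, for $y\in\R^*$. Let $\Gamma^*$ consist of all these sets $B^*$. We
call $L(\Gamma^*,\R^*)$ the \emph{derived model} of $V$ at $\delta$, although
$\delta$ need not be a limit of Woodin cardinals. It depends only on $V$ and
$\R^*$, and it does not change if $V$ is replaced by an intermediate extension
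by a poset of size less than $\delta$.

Finally, we use sharps to handle ordinal parameters. If $\Gamma$ is a family of
sets of reals and there is a measurable cardinal, then $L(\Gamma,\R)$ has a
club class of indiscernibles which, together with $\Gamma$, its elements and
the reals, generate the model. The sharp $(\Gamma,\R)^\#$ is the set of
statements $\varphi(\vec A,x,\vec u)$, with $\vec A$ a finite tuple from
$\Gamma$ and $x\in\R$, that hold in $(L(\Gamma,\R),\in,\Gamma)$ when $\vec u$
is an increasing tuple of indiscernibles. It is unique, and remains the sharp
in any larger model with the same ordinals. Thus, to obtain an elementary
embedding between two such models, it suffices to map the sets in the first
family into the second so as to preserve membership in the sharp.

\section{A generic elementary submodel}\label{submodel}

A set $a\subseteq\Pc(I)$ is \emph{stationary} in $\Pc(I)$ if for every
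$F:I^{<\omega}\to I$ some member of $a$ is closed under $F$; then
$I=\bigcup a$. Woodin's countable tower $\Q_{<\delta}$ consists of the
stationary sets in $V_\delta$, where $a\leq b$ if
$\bigcup b\subseteq\bigcup a$ and $w\cap\bigcup b\in b$ for all $w\in a$. The
\emph{weak reflection principle} WRP says that whenever $\omega_1\subseteq I$
and $S\subseteq\Pc(I)$ is stationary, there is $J$ of size $\omega_1$, with
$\omega_1\subseteq J\subseteq I$, such that $S\cap\Pc(J)$ is stationary in
$\Pc(J)$. Martin's Maximum implies both WRP and the $\omega_2$-saturation of
the nonstationary ideal $\NS$ on $\omega_1$ \cite{FMS}.

In this section we assume that there is a proper class of Woodin cardinals and
that we are in one of the following two cases.
\begin{enumerate}
\item[(I)] $\delta$ is strongly compact and $\Q=\Q_{<\delta}$. A \emph{support}
is an infinite ordinal below $\delta$.
\item[(II)] $\delta=\omega_2$, WRP holds, $\NS$ is saturated, and $\Q$ consists
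of the stationary subsets of $\Pc(\omega_1)$, ordered by inclusion. The only
\emph{support} is $\omega_1$.
\end{enumerate}
In case (II), forcing with $\Q$ is the same as forcing with $P(\omega_1)/\NS$.

By replacement, we may fix an inaccessible $\kappa>\delta$ such that
\begin{equation}\tag{$*$}
\begin{gathered}
\text{every poset in $V_{\delta+\omega}$ forces that}\\
\text{all ${<}\kappa$-universally Baire sets are universally Baire.}
\end{gathered}
\end{equation}
Fix inaccessible cardinals $\theta<\chi$ with a Woodin cardinal between
$\kappa$ and $\theta$. Then $(*)$ holds in $V_\theta$, and after forcing with
any such poset, $V_\theta[g]$ computes $\uB_g$ correctly.

Write $X\sqsubseteq Y$ if $X\subseteq Y$ and $X\cap\beta=Y\cap\beta$ for all
$\beta\in X\cap\delta$. For elementary submodels of $V_\chi$ containing
$\delta$, this implies that $X\cap y=Y\cap y$ whenever $y\in X$ has size less
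than $\delta$. In case (II) it holds as soon as $X\subseteq Y$ and
$X\cap\omega_1=Y\cap\omega_1$. Poveda's forcing $\XX$ consists of the countable
$X\prec V_\chi$ containing $\delta$, $\kappa$ and $\theta$, with $Y$ stronger
than $X$ if $X\sqsubseteq Y$. It is countably closed, by taking unions.

Let $H\subseteq\XX$ be $V$-generic and put $\X=\bigcup H$, so that
$\X\prec V_\chi$. Let $N$ be the transitive collapse of $\X\cap V_\theta$, and
let
\[\sigma:N\to V_\theta\]
be the inverse of the collapse. We write $\bar a$ for $\sigma^{-1}(a)$. If
$y\in X\in H$ and $|y|<\delta$, then $\X\cap y=X\cap y$. In particular, every
ordinal below $\bar\delta$ is countable in $V$.

Say that $X$ \emph{captures} a condition $a\in\Q$ if $a\in X$ and
$X\cap\bigcup a\in a$, and that it captures a set $D\subseteq\Q$ if it captures
a member of $D$. This is preserved when a condition of $\XX$ is strengthened.
Let
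\[G=\{\bar a:\X\text{ captures }a\}.\]
If $a,I\in X\in\XX$ and $X\cap I\in a\subseteq\Pc(I)$, then $a$ is stationary,
since $X\cap I$ is closed under all functions $I^{<\omega}\to I$ in $X$. It
follows that $G$ is a filter on $\bar\Q$. It also follows that for a support
$\alpha\in\X$ and a set $a\subseteq\Pc(\alpha)$ in $\X$,
\begin{equation}\tag{$**$}
\bar a\in G\quad\Longleftrightarrow\quad\X\cap\alpha\in a.
\end{equation}

\begin{theorem}\label{hull}
In both cases, $G$ is $N$-generic for $\bar\Q$ and $V_\theta\subseteq N[G]$.
The reals of $N[G]$ are those of $V$, and the universally Baire sets of $N[G]$
are those of $V$.
\end{theorem}

\begin{proof}
We begin with the usual way of enlarging a submodel. For $I\in X\prec V_\chi$
and $z\in I$, let $X(z)=\{f(z):f\in X,\ \mathrm{dom}(f)=I\}$. By the
Tarski--Vaught test, this is an elementary submodel of $V_\chi$ containing
$X\cup\{z\}$. If $I$ is closed under ordered pairs and so is the nonempty set
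$E\subseteq I$, then the directed union $X(E)=\bigcup_{z\in E}X(z)$ is
elementary as well.

\begin{sublemma}\label{typical}
In case {\rm(I)}, let $X\prec V_\chi$ have size less than $\delta$, with
$\delta\in X$. If $U\in X$ is a $\delta$-complete ultrafilter and
$z\in\bigcap(U\cap X)$, then $X\sqsubseteq X(z)$. If $U$ is a normal measure on
$\delta$, then $X(z)\cap z=X\cap\delta$.
\end{sublemma}

\begin{proof}
A subset of $\bigcup U$ that lies in $X$ belongs to $U$ exactly when it
contains $z$. So if $f\in X$ and $f(z)<\beta\in X\cap\delta$, then $f$ is below
$\beta$ almost everywhere, and hence constant almost everywhere. The constant
is in $X$ and equals $f(z)$. If $U$ is normal, the same argument applies
whenever $f(z)<z$, and $z$ exceeds every member of $X\cap\delta$.
\end{proof}

\begin{sublemma}\label{projection}
Let $\rho=\kappa+\omega$. Then $\X\cap V_\rho$ belongs to an intermediate
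extension $V[H_0]\subseteq V[H]$ by a poset of size at most $|V_{\rho+1}|$.
\end{sublemma}

\begin{proof}
It suffices to check that $X\mapsto X\cap V_\rho$ is a projection of $\XX$ onto
its image, ordered in the same way. Suppose that $X,Y\in\XX$ and
$X\cap V_\rho\sqsubseteq Y\cap V_\rho$. Let $X'=X(Y\cap V_\rho)$, formed with
$I=V_\rho$. If $f\in X$, $z\in Y$ and $z,f(z)\in V_{\kappa+n}$, then
$f\cap(V_{\kappa+n}\times V_{\kappa+n})$ lies in $X\cap V_\rho\subseteq Y$, so
$f(z)\in Y$. Therefore $X'\cap V_\rho=Y\cap V_\rho$, and in particular
$X\sqsubseteq X'$.
\end{proof}

\begin{sublemma}\label{cover}
Every countable $c\subseteq V_\theta$ is contained in some
$y\in\X\cap P_\delta(V_\theta)$.
\end{sublemma}

\begin{proof}
By countable closure, $c\in V$. Given $X\in\XX$, we find
$y\in P_\delta(V_\theta)$ with $c\subseteq y$ and $X\sqsubseteq X(y)$. In case
(I), take a fine $\delta$-complete ultrafilter $U\in X$ on
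$P_\delta(V_\theta)$, choose $y\in\bigcap(U\cap X)$ with $c\subseteq y$, and
apply Lemma \ref{typical}.

In case (II) we use the familiar derivation of strong forms of Chang's
conjecture from reflection (compare \cite{Todorcevic}). Let
$\mathcal F\subseteq V_{\theta+1}$ be the set of functions from
$P_\delta(V_\theta)$ to $\omega_1$. Let $S$ be the set of countable
$Z\subseteq V_{\theta+1}$ for which there is a countable
$c_Z\subseteq V_\theta$ such that no $y\in P_\delta(V_\theta)$ with
$c_Z\subseteq y$ has $f(y)\in Z$ for all $f\in Z\cap\mathcal F$. Suppose that
$S$ is stationary. By WRP it reflects to some $J\supseteq\omega_1$ of size
$\omega_1$. Write $J$ as the union of a continuous increasing chain of
countable sets $J_i$, for $i<\omega_1$, and let
$y=\bigcup\{c_{J_i}:J_i\in S\}$. For club many $i$, the set $J_i$ contains
$f(y)$ for each $f\in J_i\cap\mathcal F$. One of these sets is in $S$, which is
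a contradiction.

So $S$ is nonstationary. Since $S\in X$, we have $X\cap V_{\theta+1}\notin S$.
Hence there is $y\supseteq c$ with $f(y)\in X$ for all $f\in X\cap\mathcal F$,
and this means that $X(y)\cap\omega_1=X\cap\omega_1$.
\end{proof}

In particular, $\X\cap\delta$ is cofinal in $\delta$ and $\X\cap\theta$ is
cofinal in $\theta$.

In case (I), the next lemma is Woodin's capturing argument for the stationary
tower. A strong compactness embedding need not have $j[V_{\delta+1}]$ in its
target model, so we replace that set by a cover, as in Shelah's proof of
semistationary reflection \cite[Ch.~XIII]{Shelah}. Towers of strongly compact
height were also considered by Woodin (see \cite{Larson}).

\begin{sublemma}\label{capture}
If $X\in\XX$ and $D\in X$ is dense in $\Q$, then some $Y\sqsupseteq X$ in $\XX$
captures $D$. Consequently $G$ is $N$-generic.
\end{sublemma}

\begin{proof}
In case (II), $X$ contains an enumeration $\langle a_i:i<\omega_1\rangle$,
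possibly with repetitions, of a maximal antichain contained in $D$. Its
diagonal union contains a club, so $X\cap\omega_1\in a_i$ for some $i\in X$.
Thus $Y=X$ works.

In case (I), call a countable $Z\subseteq V_{\delta+1}$ \emph{good} if there is
a countable $E\subseteq V_\delta$ such that
\begin{enumerate}
\item[(i)] $E$ is closed under ordered pairs and under every function
$V_\delta\to V_\delta$ in $Z$;
\item[(ii)] $E\cap\beta\subseteq Z$ for all $\beta\in Z\cap\delta$;
\item[(iii)] $E$ captures $D$.
\end{enumerate}
Let $S$ consist of the countable subsets of $V_{\delta+1}$ that are not good.
It suffices to show that $S$ is nonstationary. For then $X\cap V_{\delta+1}$ is
good, with some witness $E$, and we may take $Y=X(E)$. Indeed, (i) gives
$Y\cap V_\delta=E$, so (ii) gives $X\sqsubseteq Y$, and (iii) shows that $Y$
captures $D$.

Suppose that $S$ is stationary. Let $j:V\to M$ be the ultrapower by a fine
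$\delta$-complete ultrafilter $U$ on $I=P_\delta(V_{\delta+1})$, and let
$s=[\mathrm{id}]_U$. Then $j[V_{\delta+1}]\subseteq s$, so $\delta\subseteq s$,
and $|s|^M<j(\delta)$. In $M$, define
\[
b=\{w\in\Pc(s):\text{there is }Z\in j(S)\text{ with }
Z\subseteq w\text{ and }Z\cap j(\delta)=w\cap\delta\}.
\]
We claim that $b$ is stationary in $M$. Let $F=[f]_U$ map $s^{<\omega}$ to $s$.
Choose a countable $X'\prec V_\chi$ containing $f$, $U$ and $\delta$ such that
$Z_0=X'\cap V_{\delta+1}$ is in $S$, and put
\[w=s\cap\{[f']_U:f'\in X',\ \mathrm{dom}(f')=I\}.\]
This set is countable, so it belongs to $M$ and is countable there. It is
closed under $F$ and contains every member of $j(Z_0)=j[Z_0]$. If $f'\in X'$
and $[f']_U<\delta$, then $f'$ is almost everywhere constant with value
$[f']_U$, which therefore lies in $X'$. So
$w\cap\delta=Z_0\cap\delta=j(Z_0)\cap j(\delta)$. Hence $w\in b$, proving the
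claim.

Now work in $M$. Fix a bijection $e$ of $s$ with an ordinal below $j(\delta)$.
Then $\{e[w]:w\in b\}$ is a condition of $j(\Q)$, and some $a\in j(D)$ lies
below it. Take a countable $P\prec V^M_{j(\chi)}$ containing $a$, $e$ and
$j(\delta)$ such that $P\cap\bigcup a\in a$. Then $P\cap s\in b$; let
$Z\in j(S)$ be a witness. The set $E=P\cap V^M_{j(\delta)}$ satisfies the
$M$-version of (i) because $Z\subseteq P$. It satisfies (ii) because
$Z\cap j(\delta)=P\cap\delta$, and it satisfies (iii) because it captures $a$.
So $Z$ is good in $M$, contradicting $Z\in j(S)$.
\end{proof}

The submodel $\X$ omits many sets, including some reals. Nevertheless, its
functions anticipate every element of $V_\theta$, in the following sense.

\begin{sublemma}\label{anticipate}
For every $x\in V_\theta$ there are a support $\alpha\in\X$ and a function
$f\in\X\cap V_\theta$ on $\Pc(\alpha)$ such that $f(\X\cap\alpha)=x$.
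\end{sublemma}

\begin{proof}
By Lemma \ref{cover}, $x=e(\xi)$ for some function $e\in\X\cap V_\theta$ whose
domain is a cardinal below $\delta$. It therefore suffices to treat ordinals
$\xi<\delta$ in case (I), and $\xi<\omega_1$ in case (II).

In case (II), $\X\cap\delta$ is cofinal in $\delta$, so it is uncountable in
$V[H]$ by countable closure. Given $0<\xi<\omega_1$, choose
$\beta\in\X\cap\delta$ with $\otp(\X\cap\beta)=\xi$, and a surjection
$d:\omega_1\to\beta$ in $\X$. Since $d[\X\cap\omega_1]=\X\cap\beta$, the
function $f(w)=\otp(d[w])$ works.

In case (I) we argue by density. Let $X\in\XX$. By Lemma \ref{cover} we may
assume that $\xi<\beta$ for some $\beta\in X\cap\delta$. Choose in $X$ a normal
measure $U$ on $\delta$ and a partition $\langle S_\zeta:\zeta<\beta\rangle$ of
the ordinals of countable cofinality below $\delta$ into stationary sets. Using
Lemma \ref{typical}, build a continuous $\sqsubseteq$-chain
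$\langle X_i:i<\delta\rangle$ of elementary submodels of size less than
$\delta$, with $X_0=X$ and with $\sup(X_i\cap\delta)$ strictly increasing.
These suprema form a club, so one of them, say $\sup(X_i\cap\delta)$, belongs
to $S_\xi$. It has countable cofinality, so there is a countable $Y$ with
$X\subseteq Y\prec X_i$ and $\sup(Y\cap\delta)=\sup(X_i\cap\delta)$. Then
$X\sqsubseteq Y$.

Finally, take $\alpha\in\bigcap(U\cap Y)$. The condition $Y(\alpha)$ forces
$\X\cap\alpha=Y\cap\delta$. It contains the function on $\Pc(\alpha)$ that
sends $w$ to the $\zeta$ with $\sup w\in S_\zeta$, and to $0$ if there is none.
This function sends $Y\cap\delta$ to $\xi$.
\end{proof}

We can now recover $V_\theta$ inside $N[G]$. Fix $\gamma\in\X\cap\theta$ with
$\gamma>0$. In $N$, form the set of all functions from some $\Pc(\alpha)$,
where $\alpha$ is a support, into $V_{\bar\gamma}$. To such a function $f$
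assign the value $\sigma(f)(\X\cap\sigma(\alpha))$. By Lemma \ref{anticipate},
the values are exactly the elements of $V_\gamma$. By $(**)$, applied to the
larger of the two supports, $G$ decides whether the value of one function
equals, or belongs to, the value of another. So $N[G]$ contains a structure
isomorphic to $(V_\gamma,\in)$, and hence contains its transitive collapse
$V_\gamma$. This proves that $V_\theta\subseteq N[G]$. In particular, $N$ has
height $\theta$. Since also $N[G]\subseteq V[H]$, the reals of $N[G]$ are those
of $V$.

It remains to compare the universally Baire sets. Suppose first that $A\in\uB$.
Choose trees $T,T^*\in V_\theta$ with $A=p[T]$ that are complementing for all
posets of size at most $|V_{\rho+1}|$. These trees belong to $N[G]$, and we
claim that they are ${<}\bar\kappa$-complementing there. Their projections
remain disjoint in every extension, by the absoluteness of well-foundedness.

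Suppose that some condition, in a poset $P\in N[G]$ of size less than
$\bar\kappa$, forces that a real lies in neither projection. We may assume that
$P$ is an ordering of an ordinal below $\bar\kappa$. Let $k\subseteq P$ be
$V[H]$-generic and contain this condition, and let $x\in N[G][k]$ be such a
real. Both $P$ and a name for $x$ lie in $V^N_{\bar\kappa}[G]$. This structure
is computed over $V$ from $\X\cap V_\rho$, so it belongs to the model $V[H_0]$
of Lemma \ref{projection}. Therefore $x\in V[H_0][k]$, which is an extension of
$V$ by a poset of size at most $|V_{\rho+1}|$. So $x\in p[T]\cup p[T^*]$ in
that model, and hence in $N[G][k]$ by absoluteness. This contradiction proves
the claim. By $(*)$ in $N$, the set $A$ is universally Baire in $N[G]$.

Conversely, suppose that $A$ is universally Baire in $N[G]$. By Fact
\ref{measures}, $A=W(\vec\nu)^{N[G]}$ for a system $\vec\nu\in N[G]$ whose
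entries we may identify with $\bar\kappa$-complete ultrafilters of $N$.
Applying $\sigma$ to each entry gives a $\kappa$-complete system $\vec\mu$,
which is in $V$ by countable closure. We show that $A=W(\vec\mu)^V$, so that
$A\in\uB$ by Fact \ref{measures}(b) and $(*)$.

Consider the tower $\langle\nu_n:n<\omega\rangle$ of $\vec\nu$ along a pair of
reals. If it is not countably complete in $N[G]$, it has a descending sequence
of functions $f_n$, each of which may be taken in $N$. Then
$\langle\sigma(f_n):n<\omega\rangle\in V$ is a descending sequence for
$\langle\sigma(\nu_n):n<\omega\rangle$.

Suppose instead that the tower is countably complete in $N[G]$, and let sets
$B_n\in\sigma(\nu_n)$ be given in $V$. By Lemma \ref{cover}, they all belong to
a single $y\in\X\cap P_\delta(V_\theta)$. The set
$C_n=\bigcap(\bar y\cap\nu_n)$ belongs to $\nu_n$, and
$\sigma(C_n)\subseteq B_n$. The sequence of the $C_n$ lies in $N[G]$, so there
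is $u$ with $u\res n\in C_n$ for all $n$. Then $\sigma\circ u\in V$, and
$(\sigma\circ u)\res n\in B_n$ for all $n$. So the image tower is countably
complete in $V$, as required.
\end{proof}

\section{Sealing from strongly compact cardinals}

Theorem \ref{hull} presents $(\uB,\R)$ as the universally Baire sets and reals
of a generic extension of $N$. To obtain generic absoluteness, we replace the
stationary tower in this presentation by a homogeneous forcing. The difficulty
is that there may be no Woodin cardinals, or even measurable cardinals, below
$\delta$. We get around this by making a real generic at $\delta$ itself and
then adjoining one more ordinal, after which the forcing just used has become
small.

\begin{theorem}\label{derived}
Suppose that $\delta$ is strongly compact and that there is a proper class of
Woodin cardinals.
\begin{enumerate}
\item $L(\uB,\R)$ embeds elementarily into the derived model
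$L(\Gamma^*,\R^*)$ of $V$ at $\delta$, by a map sending each $A\in\uB$ to
$A^*$.
\item If $g$ and $h$ are successively generic for posets of size less than
$\delta$, there is an elementary embedding
$L(\uB_g,\R_g)\to L(\uB_{g*h},\R_{g*h})$ sending each $A\in\uB_g$ to $A_h$.
\item Every set of reals in $L(\uB,\R)$ is ${<}\delta$-universally Baire.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the notation of Section \ref{submodel}, in case (I).

\begin{sublemma}\label{small}
Every real of $V$ lies in an extension of $N$ by a poset of size less than
$\bar\delta$.
\end{sublemma}

\begin{proof}
Fix a real $x$ and a condition $X$. By Lemma \ref{anticipate}, some
$Y\sqsupseteq X$ contains a support $\alpha$ and a function
$f:\Pc(\alpha)\to\R$ with $f(Y\cap\alpha)=x$. After applying Lemma
\ref{capture} $\omega$ times, with bookkeeping, we may assume that $Y$ captures
every dense subset of $\Q$ that belongs to $Y$. Let $U\in Y$ be a normal
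measure on $\delta$, take $\gamma\in\bigcap(U\cap Y)$, and put $Y'=Y(\gamma)$.
Then $\gamma$ is inaccessible, $Y\sqsubseteq Y'$, and
$Y\cap V_\delta\subseteq V_\gamma$.

We claim that $Y'$ captures every dense $D'\subseteq\Q_{<\gamma}$ in $Y'$.
Write $D'=d(\gamma)$ with $d\in Y$. Then $d(i)$ is dense in $\Q_{<i}$ for
$U$-almost all $i$. So $D=[d]_U$ is a dense subset of $\Q_{<\delta}$, and
$D\in Y$. By normality, $d(i)=D\cap V_i$ for almost all $i$, and therefore
$D'=D\cap V_\gamma$. Now $Y$ captures some $a\in D$. This condition lies in
$V_\gamma$, and $Y'$ still captures it, proving the claim.

If $Y'\in H$, then $\X\cap V_{\gamma+1}=Y'\cap V_{\gamma+1}$, so the
restriction of $G$ to $\Q^N_{<\bar\gamma}$ is an $N$-generic filter. It
determines $x$, since $x(n)=m$ exactly when $\X$ captures
$\{w\in\Pc(\alpha):f(w)(n)=m\}$. The lemma follows by density.
\end{proof}

\begin{sublemma}\label{representation}
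In a generic extension of $N[G]$ there is an $N$-generic
$g\subseteq\Col(\omega,{<}\bar\delta)$ for which the pair $(\Gamma^*,\R^*)$,
computed over $N$, is the pair $(\uB,\R)$ of $V$. Moreover, $\bar A^*=A$ for
every $A\in\uB\cap\X$.
\end{sublemma}

\begin{proof}
Every ordinal below $\bar\delta$ is coded by a real of $V$, and $N[x,y]$ has
only reals of $V$ when $x,y\in\R$. So Lemma \ref{small} and Fact
\ref{symmetric} give $g$ with $\R^*=\R$. If $B$ is universally Baire in $N[x]$,
then $B^*$ is its canonical extension to $N[G]$, because the set of reals of
$N[G]$ is $\R^*$. Hence $\Gamma^*\subseteq\uB$ by Theorem \ref{hull}.

Conversely, let $A\in\uB$. By Theorem \ref{hull} and Fact \ref{measures},
$A=W(\vec\nu)^{N[G]}$ for a system of $\bar\kappa$-complete ultrafilters of
$N$. By Lemma \ref{cover}, applied to the $\sigma$-images of its entries, these
entries lie in the range of a function $e\in N$ whose domain is an ordinal
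$\beta<\bar\delta$. So $\vec\nu$ is determined by $e$ and a countable sequence
of ordinals below the countable ordinal $\beta$. It follows that
$\vec\nu\in N[x]$ for some $x\in\R$. The set $B=W(\vec\nu)^{N[x]}$ is
universally Baire in $N[x]$, by Fact \ref{measures}(b) and $(*)$. Since $N[G]$
is an extension of $N[x]$ by a poset of size less than $\bar\kappa$, the
canonical extension of $B$ to $N[G]$ is $A$. Thus $A=B^*\in\Gamma^*$.

Finally, if $A\in\uB\cap\X$, take ${<}\kappa$-complementing trees
$T,T^*\in\X\cap V_\theta$ with $A=p[T]$. The map $\sigma$ sends branches of
$\bar T$ to branches of $T$, and similarly for $T^*$. Every real of $N[G]$ lies
in the projection of one of the two collapsed trees, so $\bar A^*=A$.
\end{proof}

For statement 1, fix a formula $\varphi$, a tuple $\vec A$ from $\uB$ and a
real $x$. By homogeneity, the trivial condition of $\Col(\omega,{<}\delta)$
decides the assertion
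\[\varphi(\vec A^{\,*},x,\vec u)\in(\Gamma^*,\R^*)^\#,\]
and it does so in the same way over $V$ and over $V_\theta$. Choose $H$ with
$\vec A,x\in\X$. By the elementarity of $\sigma$, the corresponding assertion
about the collapsed parameters is decided in the same way over $N$. By Lemma
\ref{representation}, that assertion says that
$\varphi(\vec A,x,\vec u)\in(\uB,\R)^\#$. Here $N[g]$ and $V_\theta$ compute
the same sharp, since both have height $\theta$ and both are contained in one
generic extension of $N[G]$. Thus $A\mapsto A^*$ preserves the sharp, and
statement 1 follows.

For statement 2, note that the hypotheses of the theorem hold in both $V[g]$
and $V[g*h]$. A derived model of $V[g*h]$ at $\delta$ is also one of $V[g]$,
and $(A_h)^*=A^*$ for $A\in\uB_g$. Applying the previous paragraph in each
model shows that $A\mapsto A_h$ preserves the sharp.

For statement 3, let $B$ be a set of reals in $L(\uB,\R)$. For suitable
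$\varphi$, $\vec A$ and $z$, it is the set of $x$ such that
$\varphi(\vec A,z,x,\vec u)\in(\uB,\R)^\#$. In an extension of $V_\theta$ by a
poset in $V_\delta$, let $\psi(x)$ be the statement
\[\Col(\omega,{<}\delta)\text{ forces }
\varphi(\vec A^{\,*},z,x,\vec u)\in(\Gamma^*,\R^*)^\#.\]
Suppose that $X\in\XX$ contains $\vec A$ and $z$, and let $N_0$ be the collapse
of $X\cap V_\theta$. Let $h\in V$ be $N_0$-generic for the collapse of a poset
$P\in X\cap V_\delta$. We claim that for every real $x\in N_0[h]$,
\[x\in B\quad\Longleftrightarrow\quad N_0[h]\models\psi(x),\]
where $\psi$ is read with the collapsed parameters. Choose $H$ containing $X$.
Since $\X$ and $X$ agree on $V_\beta$ for each $\beta\in X\cap\delta$, the
filter $h$ is $N$-generic, and the natural embedding $N_0\to N$ lifts to an
elementary embedding $N_0[h]\to N[h]$. Also $h$ is coded by a real, so the
model $N[g]$ of Lemma \ref{representation} is a
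$\Col(\omega,{<}\bar\delta)$-extension of $N[h]$. By that lemma and
homogeneity, $N[h]\models\psi(x)$ exactly when $x\in B$. This proves the claim.

We finish with Woodin's construction of trees from correct hulls (see
\cite{Steel}). Let $T$ be the tree of attempts to build a real $x$ together
with the following objects: a countable $X\prec V_\chi$ containing
$\delta,\kappa,\theta,\vec A,z$; a poset $P\in X\cap V_\delta$; a filter on
$P\cap X$ meeting every dense set in $X$; a name $\dot x\in X$ that this filter
evaluates as $x$; and a condition in the filter forcing $\psi(\dot x)$ over
$V_\theta$. Define $T^*$ in the same way from $\neg\psi$. By the claim,
$p[T]\subseteq B$ and $p[T^*]\subseteq\R\setminus B$ in $V$. So the projections
are disjoint in every extension.

If $k$ is generic for $P\in V_\delta$ and $x$ is a real of $V[k]$, then $V[k]$
has a countable elementary submodel $X$ of the ground model's $V_\chi$ that
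contains the parameters, $P$ and a name for $x$, and for which $k\cap X$ meets
every dense set in $X$. Hence $x\in p[T]\cup p[T^*]$. So the trees are
${<}\delta$-complementing, and $p[T]=B$.
\end{proof}

\begin{theorem}\label{sealing}
If there are a proper class of strongly compact cardinals and a proper class of
Woodin cardinals, then Sealing holds.
\end{theorem}

\begin{proof}
The second clause of Sealing follows from Theorem \ref{derived}(2), applied to
a strongly compact cardinal above the forcing in question. The hypothesis is
preserved by forcing, so it suffices to verify the first clause in $V$. By
Theorem \ref{derived}(3), every set of reals in $L(\uB,\R)$ is
${<}\delta$-universally Baire for arbitrarily large $\delta$, and so belongs to
$\uB$. By Fact \ref{woodins}(a), $L(A,\R)\models\AD^+$ for each such set $A$.
Since $\AD^+$ holds in a model whenever it holds in $L(A,\R)$ for each of its
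sets of reals $A$, it holds in $L(\uB,\R)$.
\end{proof}

A strongly compact cardinal need not reflect statements about larger posets, so
the proof of Theorem \ref{derived} does not answer the following question.

\begin{question}
Do one strongly compact cardinal and a proper class of Woodin cardinals imply
Sealing?
\end{question}

\section{Sealing under Martin's Maximum}

In case (II), the generic ultrapower in Theorem \ref{hull} is the one given by
the nonstationary ideal. Since $N$ is elementarily equivalent to $V_\theta$,
what we know about this ultrapower of $N$ transfers to $V$.

\begin{theorem}\label{mm}
Suppose that there is a proper class of Woodin cardinals and that Martin's
Maximum holds, or merely that {\rm WRP} holds and $\NS$ is saturated. Let $g$
be generic for $P(\omega_1)/\NS$, with generic ultrapower $j:V\to M$. Then
$j(\uB)=\uB_g$. Consequently $j$ restricts to an elementary embedding
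\[L(\uB,\R)\to L(\uB_g,\R_g)\]
sending each $A\in\uB$ to $A_g$.
\end{theorem}

\begin{proof}
We use the notation of Section \ref{submodel}, in case (II). Suppose that
$a\in\Q$ forces $j(\uB)\neq\uB_g$. By $(*)$, it also forces this over
$V_\theta$. Since $a$ is stationary, some $X\in\XX$ captures it. Choose $H$
containing $X$, so that $\bar a\in G$.

By $(**)$, the map $[f]_G\mapsto\sigma(f)(\X\cap\omega_1)$ embeds the
ultrapower of $N$ by $G$ into $V_\theta$, and by Lemma \ref{anticipate} it is
onto. So that ultrapower is $V_\theta$, and its embedding is $\sigma$. Now
$\sigma((\uB)^N)$ is the $\uB$ of $V$, which by Theorem \ref{hull} is the
collection of universally Baire sets of $N[G]$. This contradicts what $\bar a$
forces over $N$.

By saturation, $M$ contains all the reals of $V[g]$, so $j$ maps $L(\uB,\R)$
elementarily into $L(\uB_g,\R_g)$. If $T,T^*$ are ${<}\kappa$-complementing
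trees for $A$, then $p[T]\subseteq p[j(T)]$ and $p[T^*]\subseteq p[j(T^*)]$ in
$V[g]$. It follows that $j(A)=A_g$.
\end{proof}

\section{Failures of $V=\text{Ultimate }L$}

Let $C$ be the set of reals that are ordinal definable in $L(A,\R)$ for some
$A\in\uB$. Woodin's axiom $V=\text{Ultimate }L$ includes the existence of a
proper class of Woodin cardinals, and it implies that every real belongs to $C$
\cite{Woodin}. We use nothing else about this axiom.

\begin{theorem}\label{countable}
Suppose that there is a proper class of Woodin cardinals. If there is a
strongly compact cardinal, or if {\rm WRP} holds and $\NS$ is saturated, then
$C$ is countable.
\end{theorem}

\begin{proof}
The universally Baire sets are prewellordered by Wadge rank, and $L(A,\R)$
depends only on the rank of $A$. So $C$ has a definable well-ordering: order
its members first by the least Wadge rank of a witness $A$, and then by the
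canonical well-ordering of the ordinal definable reals of $L(A,\R)$. Thus every
member of $C$ is ordinal definable, both in $V$ and in $(L(\uB,\R),\in,\uB)$.
We also need the following standard consequence of Fact \ref{woodins}.

\begin{sublemma}\label{invariant}
If there is a proper class of Woodin cardinals, then $C$ is the same in $V$ and
in all its generic extensions.
\end{sublemma}

\begin{proof}
By Fact \ref{woodins}(a), $x\in C$ if and only if some $B\in\uB$ codes a sharp
$(A,\R)^\#$ containing the statement that $x$ is ordinal definable. Coding such
a sharp is expressible in $(H(\omega_1),\in,B)$. So by Fact \ref{woodins}(b),
the statement $x\in C$ is generically absolute. If $x\in C^{V[g]}$, pass to a
further extension that is a $\Col(\omega,\lambda)$-extension of $V$ for some
$\lambda$. There $x$ is still in $C$, so it is ordinal definable, and hence
$x\in V$ by homogeneity.
\end{proof}

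Suppose that $\delta$ is strongly compact. By homogeneity, every real that is
ordinal definable in $(L(\Gamma^*,\R^*),\in,\Gamma^*)$ belongs to $V$, and
$\R^V$ is countable in that model. By Theorem \ref{derived}(1),
$(L(\uB,\R),\in,\uB)$ also has only countably many ordinal definable reals.

Suppose instead that WRP holds and $\NS$ is saturated, and that
$f:\omega_1\to C$ is injective. Let $j:V\to M\subseteq V[g]$ be as in Theorem
\ref{mm}. Since $M$ and $V[g]$ have the same reals and the same universally
Baire sets, $j(C)=C^{V[g]}$. So the real $x=j(f)(\omega_1^V)$ belongs to $V$,
by Lemma \ref{invariant}. Then $j(x)=x$ is in the range of $j(f)$, so
$x=f(\xi)=j(f)(\xi)$ for some $\xi<\omega_1^V$. This contradicts the
injectivity of $j(f)$.
\end{proof}

\begin{corollary}\label{ultimate}
Suppose that $V=\text{\rm Ultimate }L$, or merely that there is a proper class
of Woodin cardinals and $C$ is uncountable. Then there is no strongly compact
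cardinal, and Martin's Maximum fails in every generic extension that preserves
$\omega_1$.
\end{corollary}

\begin{proof}
By Lemma \ref{invariant}, $C$ remains uncountable in every generic extension
preserving $\omega_1$. Apply Theorem \ref{countable} in $V$ and in each such
extension.
\end{proof}

Under Goldberg's Ultrapower Axiom the least strongly compact cardinal is
supercompact \cite{Goldberg}, so for models of that axiom the first conclusion
about Ultimate $L$ also follows from \cite{Poveda}. The second conclusion goes
further than the absence of supercompact cardinals. That absence blocks the
usual iteration for Martin's Maximum, while the corollary rules out every
forcing that preserves $\omega_1$.

The quotient $P(\omega_1)/\NS$ need not be homogeneous, and we have no analogue
of Lemma \ref{small} in case (II). This leaves us with one more question.

\begin{question}
Do Martin's Maximum and a proper class of Woodin cardinals imply Sealing? Do
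they at least imply that every set of reals in $L(\uB,\R)$ is universally
Baire?
\end{question}

\end{document}
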